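\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\1}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ecc}{\operatorname{ecc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ev}{j\ \mathrm{even}}
\newcommand{\od}{j\ \mathrm{odd}}

\title{Vertical edge profiles and the limit laws of distances\\ in high genus triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
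We determine the asymptotic law of graph distances, without rescaling, in a uniform triangulation with $2n$ faces and genus $g\sim\theta n$, where $0<\theta<1/2$. The starting point is a product formula, valid in every genus, which counts pointed triangulations through the vertical edge profile of a labelled tree. First, we deduce that the distance profiles seen from all the vertices are translates of one explicit curve, up to square-root fluctuations. Second, we obtain explicit limit laws, in total variation, for the distances between any fixed number of uniform vertices, for the eccentricity of a uniform vertex, and for the diameter. In particular, we compute the two-point function of high genus triangulations.
\end{abstract}

\section{Introduction}

We study distances in a uniform random triangulation whose genus is proportional to its size. In the planar case, distances from a marked vertex are the labels of a random tree, and this leads to exact formulas for their law \cite{BDG03,BDG04}. Labelled trees also describe the distance profile in fixed genus \cite{Cha10}. In high genus, the known results come from other methods. Budzinski and Louf \cite{BL} identified the local limit. Budzinski, Chapuy and Louf \cite{BCL} proved that the diameter is of order $\log n$ and that the difference of two typical distances is tight, and they conjectured the first-order constants. Lions \cite{Lions} then proved that the typical distance divided by $\log n$ converges to a constant. To our knowledge, no limit law was known for these distances, nor tightness around a deterministic sequence.

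\medskip

Our first goal is to make labelled trees usable in this regime. Dan and Metz-Donnadieu \cite{DMD} count trees with a prescribed vertical edge profile by a product over the labels, and explain this factorisation by the Markov property found in \cite{MD}. Earlier formulas of this kind appear in \cite{BM,BMC,CL}. We observe that the factorisation survives in arbitrary genus, because handles are created by gluing vertices \emph{with the same label}. We then find the profiles that dominate the product when $g\sim\theta n$. The result (Theorem~\ref{thm:profile}) gives the number of vertices at each distance from each vertex.

\medskip

Our second goal is to describe distances at the scale of a single edge. We obtain the following limit laws, with all constants explicit.
\begin{itemize}[label=\scriptsize$\bullet$]
\item Theorem~\ref{thm:dist}.1: the matrix of distances between finitely many uniform vertices.
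\item Theorem~\ref{thm:dist}.2: the eccentricity of a uniform vertex.
\item Theorem~\ref{thm:diam}: the diameter.
\end{itemize}

Several ingredients come from elsewhere. Gluing equally labelled vertices of a tree is Chapuy's idea \cite{Cha10}. We use it through the bijection of Chapuy, F\'eray and Fusy \cite{CFF}, which Ray \cite{Ray} applied to distances in one-face maps of high genus. The dominant profile is a soliton solution of the recurrence that governs planar distances \cite{BDG03,DF}. We prove its optimality with a sum rule for Jacobi matrices, in the manner of Killip and Simon \cite{KS}, and the optimal value is the instanton action familiar from matrix models \cite{David}. The role of long planar tentacles in the diameter was pointed out in \cite{BCL}.

\section{Main results}

\subsection{The model}
Triangulations are rooted and orientable, and may have loops and multiple edges. Let $\tau(n,g)$ be the number of triangulations of genus $g$ with $2n$ faces. We call $n$ their \emph{size}; they have $V=n+2-2g$ vertices. Fix $\theta\in(0,1/2)$ and $g=g_n$ with $g/n\to\theta$, and let $T$ be uniform among these triangulations. Write $d$ for the graph distance and, for a vertex $u$,
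\[
N_k(u)=\mathrm{Card}\{v: d(u,v)=k\},\qquad h(u)=\frac1V\sum_v d(u,v),\qquad \ecc(u)=\max_v d(u,v).
\]
Let $\kappa=\kappa_n>0$ be the solution of
\begin{equation}\label{eq:kappa}
\frac{3\kappa}{(\cosh\kappa+5)\tanh(\kappa/2)}=1-\frac{2g}{n}.
\end{equation}
After a change of variable, this is the equation that selects the local limit in \cite{BL}. Its solution is unique and analytic in $g/n$, so $\kappa$ has a limit $\kappa_\theta\in(0,\infty)$. Set
\[
a=\frac\kappa2,\qquad M=\frac{n-2g}{\kappa},\qquad L=\frac1\kappa\log\big(16M\sinh^4a\,\tanh a\big)=\frac{\log n}{\kappa}+O(1).
\]

\subsection{The distance profile}
For $y\in\mathbb R$, let
\[
s(y)=M\log\Big(1+\frac{\sinh^2a}{\cosh^2(ay)}\Big).
\]

\begin{theorem}[Distance profile]\label{thm:profile}
There is a constant $C=C(\theta)$ such that, with probability tending to one, for every vertex $u$ of $T$ and every $k\in\Z$,
\begin{equation}\label{eq:profile}
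\big|N_k(u)-s(k-h(u))\big|\le C\Big(\sqrt{s(k-h(u))}\,\log^2n+\log^4n\Big).
\end{equation}
\end{theorem}

\subsection{Limit laws}
Let $G_i$ and $G_{ij}$ be standard Gumbel variables, with distribution function $\exp(-e^{-x})$, and let $U_i$ be uniform on $[0,1]$. Let $(\xi_i)$ be the points of a Poisson process on $\mathbb R$ with intensity $e^{-x}dx$. All of these are independent. We write $Y_n\approx Y_n'$ if the total variation distance between the two laws tends to zero.

\begin{theorem}[Law of distances]\label{thm:dist}
Let $u_1,\dots,u_m$ be independent uniform vertices of $T$, with $m$ fixed.
\begin{enumerate}
\item The vector $(h(u_i)-L)_{i\le m}$ converges in law to $(G_i/\kappa_\theta-U_i)_{i\le m}$, and
\[
\big(d(u_i,u_j)\big)_{i<j}\approx\Big(\Big\lceil L+\frac{G_i+G_j-G_{ij}}{\kappa}-U_i-U_j\Big\rceil\Big)_{i<j}.
\]
\item We have $\ecc(u_1)\approx\big\lceil 2L-2+(G_1+G_2)/\kappa-U_1\big\rceil$.
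\end{enumerate}
\end{theorem}

\begin{theorem}[Law of the diameter]\label{thm:diam}
Let $\Xi=\max_{i<j}(\xi_i+\xi_j-G_{ij})$. Then
\[
\diam(T)\approx\big\lceil 3L-4+\Xi/\kappa\big\rceil.
\]
\end{theorem}

A first moment computation restricted to points $\xi_i\le b$ shows that only finitely many pairs exceed any given level. Hence $\Xi$ is finite, attained and has no atom.

\begin{remark}
The ratios $1:2:3$ agree with the predictions of \cite{BCL}. They also occur for the complete graph with exponential edge lengths \cite{Janson}, whose diameter is governed by a variable of the same form as $\Xi$ \cite{BvdH}. The fluctuations are thus of mean-field type, although $T$ is locally planar and far from a tree.
\end{remark}

\subsection{A product formula in arbitrary genus}

\begin{definition}
A \emph{coding tree} is a finite plane tree with integer labels in which the list of labels of the children of a node labelled $j$ is one of
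\[
\varnothing,\ (j-1,j),\ (j+1,j)\quad\text{if $j$ is even},\qquad
\varnothing,\ (j-1),\ (j+1),\ (j,j)\quad\text{if $j$ is odd}.
\]
A \emph{decorated tree} is a coding tree with root label $0$, together with a permutation of its leaves that preserves labels. Cycles with an even label must have odd length, and cycles with an odd label must have length $3$.
\end{definition}

Among the $n_j$ nodes labelled $j$, let $x_j^\pm$ count those with a child labelled $j\pm1$, let $b_j$ count those with children $(j,j)$, and let $l_j$ count the leaves. Let $v_j$ be the number of cycles labelled $j$. We call $(x_j^-,x_j^+,b_j,l_j,v_j)_{j\in\Z}$ the \emph{profile}. It is the vertical edge profile of \cite{DMD}, enriched by the cycle counts. We have $n_j=l_j+x_j^-+x_j^++b_j$, and counting nodes by their parents gives
\begin{equation}\label{eq:rel}
l_j=\1_{j=0}+x^+_{j-1}+x^-_{j+1}\quad(j\text{ even}),\qquad n_j=x^+_{j-1}+x^-_{j+1}+2b_j\quad(j\text{ odd}).
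\end{equation}
The size $n$, the genus $g$ and the number $\nu$ of a decorated tree are defined by
\[
n=\sum_{\od}(x_j^-+x_j^++2v_j),\qquad 2g=\sum_j(l_j-v_j),\qquad \nu=\sum_j(x_j^-+x_j^+).
\]
Summing \eqref{eq:rel} yields
\begin{equation}\label{eq:euler}
2n=\nu+\sum_{\od}(b_j+v_j),\qquad \sum_{\ev}v_j=n+1-2g.
\end{equation}
Let $\mathcal T(n,g)$ be the set of decorated trees of size $n$ and genus $g$. Put $\alpha_j(l,v)=[w^l]\Psi_j(w)^v/v!$, where $\Psi_j(w)=\operatorname{artanh}w$ for even $j$ and $\Psi_j(w)=w^3/3$ for odd $j$.

\begin{proposition}[Product formula]\label{prop:product}
Let $n\ge\max(1,2g)$.
\begin{enumerate}
\item Consider a profile satisfying \eqref{eq:rel} whose occupied labels form an interval. The number of decorated trees with this profile is
\begin{equation}\label{eq:W}
W=\prod_j\frac{(n_j-1)!\,\alpha_j(l_j,v_j)}{x_j^-!\,x_j^+!\,b_j!}\ \prod_{j>0}x^+_{j-1}\prod_{j<0}x^-_{j+1},
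\end{equation}
where $j$ ranges over the occupied labels.
\item We have $4^{-g}\sum_{\mathcal T(n,g)}1/\nu=V\tau(n,g)/(6n)$.
\item Let $\rho$ be a uniform vertex of $T$. Pick uniformly an edge whose ends are at different distances from $\rho$, and call these distances $k_0-1$ and $k_0$. There is a coupling with an element of $\mathcal T(n,g)$ sampled proportionally to $1/\nu$, such that the smallest even label is $2(1-k_0)$ and, for $k\ge1$,
\[
N_k(\rho)=v_{2(k-k_0)}.
\]
Moreover, $n_{2(k-k_0)}-\1_{k=k_0}$ edges of $T$ join distance $k-1$ to distance $k$.
\end{enumerate}
\end{proposition}

From now on, ``the tree'' refers to this coupling. Since $n+1-2g\le\nu\le2n$, its law is within constant factors of the uniform law on $\mathcal T(n,g)$.

\section{Preliminaries}

\subsection{Conventions and known estimates}
The constants $c,C>0$ may change from line to line. They depend only on $\theta$ and on parameters declared to be fixed. A quantity is \emph{negligible} if it is $O(n^{-r})$ for every $r$. We set
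\[
H=\log^2n,\qquad \Lambda=\log^4n,\qquad \sigma=\sinh^2a.
\]
All our estimates also apply when $n$ and $g$ are changed by $O(1)$. We use three facts about high genus triangulations.
\begin{enumerate}[label=(F\arabic*)]
\item $\PP(\diam T\le C\log n)\to1$ \cite[Theorem 1]{BCL}.
\item The degree of the root vertex is tight, by the local convergence of \cite{BL}. Equivalently, the degree of a uniform vertex is uniformly integrable.
\item $\tau(n',g-1)\le Cn^{-2}\tau(n,g)$ for $n'\in\{n,n+1\}$. Indeed, the recurrence of \cite{GJ} gives $\tau(n,g)\ge n^2\tau(n-2,g-1)$, and $\tau(n-1,g)/\tau(n,g)$ has a positive limit \cite[Lemma 26]{BL}.
\end{enumerate}

\subsection{Proof of the product formula (Proposition~\ref{prop:product})}
Consider ordered forests of $p$ coding trees with root label $j_0$, and regard labels as types. We extract coefficients in the law of the total progeny of a multitype forest \cite[Theorem 1.2]{CL}. The number of forests with prescribed $(x_j^\pm,b_j,l_j)$ is the product of the factors $(n_j-1)!/(l_j!\,x_j^-!\,x_j^+!\,b_j!)$, times the determinant that counts spanning arborescences of the graph of types weighted by the edge counts. That graph is a path, so the number is
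\begin{equation}\label{eq:forest}
p\prod_j\frac{(n_j-1)!}{l_j!\,x_j^-!\,x_j^+!\,b_j!}\prod_{j>j_0}x^+_{j-1}\prod_{j<j_0}x^-_{j+1}.
\end{equation}
This is the label-dependent form of \cite[Proposition 2.7]{DMD}. It also holds, with products over $j\ge j_0$, for forests stopped at label $j_0-1$. Multiplying by the numbers $l_j!\,\alpha_j(l_j,v_j)$ of permutations gives \eqref{eq:W}.

Next we use the bijection of Bouttier, Di Francesco and Guitter \cite{BDG04} in genus $g$; see \cite[Section 3]{Cha09} and \cite[Section 4.2]{Bet}. It maps pointed triangulations to \emph{mobiles}, considered up to an even shift of labels. A mobile is a one-face map of genus $g$ with
\begin{itemize}[label=\scriptsize$\bullet$]
\item white vertices, which have even labels, and black vertices, which have odd labels and degree $3$;
\item edges with odd labels, each end of an edge labelled $j$ being a black vertex labelled $j$ or a white vertex labelled $j\pm1$.
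\end{itemize}
The white vertices are the vertices $v\ne\rho$, labelled $2d(\rho,v)$. An edge labelled $2k+1$ crosses each edge whose two ends are at distance $k$. A face with three such sides receives a black vertex, and each other face gives one white corner. The corners of $v$ correspond to the edges that lead from $v$ closer to $\rho$. Thus the choice made in point 3 produces a mobile rooted at a white corner, with probability inversely proportional to its number of white corners. Shift the labels so that the root has label $0$.

By \cite[Theorem 5]{CFF}, after forgetting the signs, $4^g$ copies of the rooted one-face maps of genus $g$ correspond to plane trees equipped with a permutation of their vertices whose cycles have odd lengths, with $\sum(\text{length}-1)=2g$. The vertex-rooted graph of the map is obtained by merging each cycle. The constraints defining a mobile involve only this graph, so they transfer to the tree. A black vertex becomes either one vertex of degree $3$ or a cycle of three leaves.

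Finally, replace each edge of this tree by a node with the same label. Replace each white vertex with $r$ child edges by a chain of $r+1$ nodes: the first $r$ carry these edges and the last is a leaf. The node of an edge has one, two or no children according as the edge leads to a white vertex, a black vertex of degree $3$ or a black leaf. This is a bijection onto decorated trees. White vertices of the mobile become cycles with an even label, there are $n_j-\1_{j=0}$ white corners labelled $j$, and there are $\nu$ white corners in all. By \eqref{eq:euler} the number of faces is $2n$. Points 2 and 3 follow. \qed

\subsection{A recurrence and a planar tree}
Set
\[
\gamma=\frac1{2\cosh a},\qquad R=\sqrt{1+8\gamma^2},\qquad t=\gamma R^{-3/2},\qquad S=\frac{1-1/R}{2t},\qquad \lambda=t^2,
\]
so that $R=1+2tRS$ and $S=2tR+tS^2$. Let
\begin{equation}\label{eq:A}
A=\sinh2a-2a-\tfrac83\gamma\sinh^3a=\tfrac13(\cosh\kappa+5)\tanh a-\kappa.
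\end{equation}
Equation \eqref{eq:kappa} says exactly that $MA=2g$. Consider the recurrence
\begin{equation}\label{eq:rec}
\gamma(X_{j-1}+X_{j+1})=f_j(X_j),\qquad f_j(x)=\begin{cases}x/(1+x)&\text{if $j$ is even},\\ x-\gamma x^2&\text{if $j$ is odd}.\end{cases}
\end{equation}
For $h\in\mathbb R$, the numbers $C_k=\cosh(a(k-h))$ satisfy $\gamma(C_{k-1}+C_{k+1})=C_k$ and $C_{k-1}C_{k+1}=C_k^2+\sigma$. It follows that \eqref{eq:rec} is solved by the \emph{soliton}
\[
X^h_{2k}=\frac{\sigma}{C_k^2},\qquad X^h_{2k+1}=\frac{\sigma}{C_kC_{k+1}}.
\]
We have $X_j^h\asymp e^{-a|j-2h|}$ and $X^h_j=4\sigma e^{-a|j-2h|}(1+O(e^{-a|j-2h|}))$. Also $s(k-h)=M\log(1+X^h_{2k})=M\log(C_{k-1}C_{k+1}/C_k^2)$, so by telescoping
\begin{equation}\label{eq:psi}
\frac1{M\kappa}\sum_{i>k}s(i-h)=\psi\big(e^{\kappa(k-h)}\big),\qquad \psi(w)=\int_0^1\frac{du}{1+we^{\kappa u}}.
\end{equation}
Thus $s(\cdot-h)/(M\kappa)$ is the law of $\lceil h+(G_1-G_2)/\kappa-U_1\rceil$, whose mean is $h$.

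Let $\Pi_j$ be the law of the following Bienaym\'e--Galton--Watson coding tree with root label $j$. An even node is a leaf with probability $1/R$, and has each of the other two lists of children with probability $tS$. An odd node has two children with probability $tS$, and each possible single child with probability $tR/S$. Put $\vartheta_j=1$ for even $j$ and $\vartheta_j=\sqrt R/S$ for odd $j$.

\begin{lemma}\label{lem:planar}
This tree is subcritical, so its size has an exponential tail. Moreover,
\begin{equation}\label{eq:green}
\Pi_i[n_j]=R\coth a\,\frac{\vartheta_i}{\vartheta_j}\,e^{-a|i-j|},\qquad \Pi_i[n_jn_k]\le Ce^{-a(\max(i,j,k)-\min(i,j,k))}.
\end{equation}
For $j\ge0$,
\begin{equation}\label{eq:hit}
\Pi_j(n_0>0)=4\sigma\vartheta_j\,e^{-a(j+2)}\big(1+O(e^{-aj})\big).
\end{equation}
\end{lemma}

\begin{proof}
After conjugation by $\vartheta$, the mean matrix has $1-1/R$ on the diagonal and $\gamma/R$ next to it. Since $2\gamma<1$, the tree is subcritical, and inversion gives the first formula. Decomposing a pair of nodes at their last common ancestor bounds the second moment by $C\sum_me^{-a(|m-i|+|m-j|+|m-k|)}$.

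Let $Y_{2k}=\sigma/\sinh^2(a(k+1))$ and $Y_{2k+1}=\sigma/(\sinh(a(k+1))\sinh(a(k+2)))$, as in \cite{DF}. Then $-Y$ solves \eqref{eq:rec} for $j\ge1$. Equivalently, $y_j=1-\vartheta_jY_j\in[0,1]$ is the expected product of the values of $y$ at the children of a node labelled $j$. Since $y_0=0$ and the tree is finite, $y_j=\Pi_j(n_0=0)$.
\end{proof}

\subsection{A conditioning lemma}
\begin{lemma}\label{lem:cond}
Let $\omega_1,\dots,\omega_p$ be i.i.d., with $n^{1/20}\le p\le Cn$, and let $\chi_i=\chi(\omega_i)$ take values in $\Z$ or $\Z^2$. Assume that, uniformly in $n$, the law of $\chi_1$ has an exponential moment and gives mass at least $c$ to some point and to its translates by the basis vectors. Condition on $\sum_i\chi_i=y$, where $|y-p\E\chi_1|\le p^{2/3}$. Then the event $\max_i|\chi_i|>H$ has negligible probability. For fixed $m$, the law of $(\omega_1,\dots,\omega_m)$ has density $1+O(n^{-c})$ with respect to the product law on $\{\max_{i\le m}|\chi_i|\le H\}$.
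\end{lemma}

\begin{proof}
Tilt the law exponentially so that $\chi_1$ has mean $y/p$. The conditional law is unchanged, and the tilt is $O(p^{-1/3})$. By the local limit theorem with remainder \cite[Section 22]{BR}, the conditioning now has probability at least $c/p$. This probability changes by a factor $1+O(n^{-c})$ when $p$ is replaced by $p-m$ and $y$ is moved by $O(H)$. Both claims follow.
\end{proof}

\section{The distance profile (Theorem~\ref{thm:profile})}

We rewrite \eqref{eq:W} as an exponential factor times a probability. A sum rule bounds the first factor, and the second forces the profile to follow \eqref{eq:rec}.

\subsection{A Poisson form of the product formula}
Let $M'>0$ and let $X=(X_j)$ be nonnegative and summable. Define
\[
\begin{array}{llll}
\delta_j=RX_j/2,&\varphi_j=R+\delta_j,&\bar n_j=2M'\delta_j&\quad(j\text{ even}),\\[2pt]
\delta_j=\sqrt RX_j/2,&\varphi_j=S+\delta_j,&\bar n_j=2M'\delta_j\varphi_j&\quad(j\text{ odd}).
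\end{array}
\]
Let $P_{X,M'}$ be the law of the family $(x_j^\pm,b_j,l_j,v_j)$ built from the following independent Poisson variables.
\begin{itemize}[label=\scriptsize$\bullet$]
\item For every $j$, the variable $x_j^\pm$ has mean $2M't\delta_j\varphi_{j\pm1}$.
\item For odd $j$, $b_j$ has mean $2M't\delta_j\varphi_j^2$ and $v_j=l_j/3$ has mean $2M't\delta_j^3/3$.
\item For even $j$ and odd $i$, the number of cycles of length $i$ has mean $2M'w_j^i/i$, where $w_j=\delta_j/\varphi_j$. Then $v_j$ is the total number of these cycles, $l_j$ is their total length, and $b_j=0$.
\end{itemize}
We denote means under $P_{X,M'}$ by bars. For even $j$, we have $\bar v_j=M'\log(1+X_j)$ and $\bar l_j=M'(X_j+f_j(X_j))/2$. Writing $E_j=\gamma(X_{j-1}+X_{j+1})-f_j(X_j)$, substitution gives
\begin{equation}\label{eq:defect}
\begin{aligned}
\bar x^+_{j-1}+\bar x^-_{j+1}-\bar l_j&=M'\varphi_jE_j/R&&(j\text{ even}),\\
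\bar x^+_{j-1}+\bar x^-_{j+1}+2\bar b_j-\bar n_j&=M'\varphi_jE_j/\sqrt R&&(j\text{ odd}).
\end{aligned}
\end{equation}
If $E_j=0$, we also have $\bar n_j=\bar l_j+\bar x_j^-+\bar x_j^++\bar b_j$. Finally, let
\[
I(X)=\sum_{\ev}\big(X_j-\log(1+X_j)\big)+\sum_{\od}\Big(\frac{X_j^2}2-\frac{\gamma X_j^3}3\Big)-\gamma\sum_jX_jX_{j+1}.
\]

\begin{lemma}\label{lem:poisson}
Consider a profile $\pi$ of any size $n'$ and genus $g'$. Fix $M'>0$ and define $X$ by $\bar n_j=n_j$ for all $j$. Then
\begin{equation}\label{eq:poisson}
4^{-g'}\lambda^{n'}W=\Gamma\,(M')^{2g'}e^{-M'I(X)}P_{X,M'}(\pi),
\end{equation}
where, with products over the occupied labels,
\[
\Gamma=\varphi_0\prod_j\frac{n_j!\,e^{n_j}}{n_j^{n_j+1}}\prod_{j>0}x^+_{j-1}\prod_{j<0}x^-_{j+1}.
\]
\end{lemma}

\begin{proof}
Put $N=2M'$. For a Poisson law $P$ with mean $\mu$, we have $1/x!=e^\mu\mu^{-x}P(x)$. In the same way,
\[
\alpha_j(l,v)=e^{\bar v_j}N^{-v}w_j^{-l}P(l,v)\quad(j\text{ even}),\qquad t^v\alpha_j(l,v)=e^{\bar v_j}N^{-v}\delta_j^{-l}P(l,v)\quad(j\text{ odd}).
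\]
Insert these in $N^{-2g'}t^{2n'}W$. The powers of $t$ cancel by \eqref{eq:euler}. Each node labelled $j$ contributes $(N\delta_j)^{-1}$. By \eqref{eq:rel}, the exponent of $\varphi_j$ is $\1_{j=0}$ for even $j$ and $-n_j$ for odd $j$. These powers therefore multiply to $\varphi_0\prod_jn_j^{-n_j}$. The sum of all the Poisson means, minus $\sum_jn_j$, equals
\[
N\Big[2t\sum_j\delta_j\delta_{j+1}+\sum_{\ev}\Big(\frac12\log\Big(1+\frac{2\delta_j}R\Big)-\frac{\delta_j}R\Big)+\sum_{\od}\Big(\frac{4t\delta_j^3}3-\frac{\delta_j^2}R\Big)\Big],
\]
which is $-M'I(X)$.
\end{proof}

\subsection{A sum rule}
For a finitely supported $X\ge0$, let $\mathbf J(X)$ be the symmetric tridiagonal operator on $\ell^2(\Z)$ with entries $\mathbf J_{k,k}=X_{2k+1}$ and $\mathbf J_{k-1,k}=\sqrt{1+X_{2k}}$. Its essential spectrum is $[-2,2]$.

\begin{lemma}\label{lem:sumrule}
If the top of the spectrum of $\mathbf J(X)$ equals $1/\gamma=2\cosh a$, then $I(X)\ge A$.
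\end{lemma}

\begin{proof}
Write $\mathbf J=\mathbf J(X)$, $\mathbf J_0=\mathbf J(0)$ and
\[
D(z)=\prod_k(1+X_{2k})^{-1/2}\,\det\big[(\mathbf J-z-z^{-1})(\mathbf J_0-z-z^{-1})^{-1}\big],\qquad|z|<1.
\]
We use the following facts from scattering theory \cite[Chapter 10]{Teschl}. The function $D$ is rational with real coefficients and has no pole in the open unit disc. Its zeros there are real and simple, and are the $\zeta$ such that $\zeta+1/\zeta$ is an eigenvalue. On the unit circle, $1/D$ is the transmission coefficient, so $|D|\ge1$.

Let $T_m=\operatorname{Tr}(\mathbf J^m-\mathbf J_0^m)$. Then
\[
T_1=\sum_{\od}X_j,\quad T_2=\sum_{\od}X_j^2+2\sum_{\ev}X_j,\quad T_3=\sum_{\od}\big(X_j^3+3X_j(2+X_{j-1}+X_{j+1})\big).
\]
The expansion $\log D(z)=\sum c_mz^m$ begins with
\[
c_0=-\tfrac12\sum_k\log(1+X_{2k}),\qquad c_1=-T_1,\qquad c_2=-T_2/2,\qquad c_3=T_1-T_3/3.
\]
Hence $I(X)=2c_0-c_2+\gamma(c_3-c_1)$. This expression is additive over the factorisation of $D$ into an outer function and Blaschke factors. The outer function contributes
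\[
\frac2\pi\int_0^{2\pi}\sin^2u\,(1-2\gamma\cos u)\log|D(e^{iu})|\,du\ge0.
\]
The factor of a zero $\zeta=\pm e^{-y}$ has $c_0=-y$ and $c_m=(\zeta^m-\zeta^{-m})/m$. It contributes
\[
\sinh2y-2y\mp\tfrac83\gamma\sinh^3y=\int_0^y4\sinh^2u\,(1\mp2\gamma\cosh u)\,du.
\]
Positive zeros have $y\le a$, so every contribution is nonnegative. The zero $e^{-a}$ contributes $A$.
\end{proof}

\subsection{Regular profiles}
Call a tree \emph{short} if it has at most $3H$ occupied labels. This holds when $\ecc(\rho)\le H$.

Fix a profile and let $M'$ decrease from $\infty$ to $0$ in Lemma~\ref{lem:poisson}. The top of the spectrum of $\mathbf J(X)$ moves continuously from $2$ to $\infty$. We attach to the profile a pair $(X,M')$ for which it equals $1/\gamma$. Since the entries of $\mathbf J(X)$ are nonnegative, this forces
\begin{equation}\label{eq:maxX}
c\le\max_jX_j\le C.
\end{equation}
A short tree with profile $\pi$ is called \emph{regular} if
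\[
(M'/M)^{2g}e^{-(M'-M)A}\ge e^{-\Lambda}\qquad\text{and}\qquad P_{X,M'}(\pi)\ge e^{-\Lambda}.
\]

\begin{proposition}\label{prop:count}
\leavevmode
\begin{enumerate}
\item For $1\le g'\le n'\le Cn$, the number of short trees in $\mathcal T(n',g')$ is at most
\[4^{g'}\lambda^{-n'}\big(2g'/(eA)\big)^{2g'}e^{C\log^3n}.\]
\item We have $\mathrm{Card}\,\mathcal T(n,g)\ge4^g\lambda^{-n}(M/e)^{2g}e^{-C\log^2n}$.
\item The tree is short and not regular with probability at most $e^{-\Lambda/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are $e^{O(\log^3n)}$ short profiles, and $|\log\Gamma|=O(\log^3n)$ for each of them. Point 1 follows from \eqref{eq:poisson} and Lemma~\ref{lem:sumrule}, by maximising $(M')^{2g'}e^{-M'A}$. For $g'=g$ the maximum is at $M'=M$, and an irregular profile loses a further factor $e^{-\Lambda}$. So point 3 follows from point 2.

To prove point 2, we round the means associated with $(X^0,M)$. By \eqref{eq:defect} they satisfy \eqref{eq:rel}, without the root term. Their size is
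\[
\sum_{\ev}\bar l_j+2\sum_{\od}\bar v_j=M\Big(\frac12\sum_{\ev}\big(X^0_j+f_j(X^0_j)\big)+\frac\gamma6\sum_{\od}(X_j^0)^3\Big).
\]
Let $t_k=\tanh(ak)$, $\Delta_k=t_{k+1}-t_k=(1-t_kt_{k+1})\tanh a$ and $Q=\sum\Delta_k^2$. Then $X^0_{2k}=\sigma(1-t_k^2)$ and $X^0_{2k+1}=\Delta_k\sinh a$. Summing $\Delta_k$, $2-t_k^2-t_{k+1}^2$ and $t_{k+1}^3-t_k^3$ over $k$ gives
\[
\sum\Delta_k=2,\qquad\sum(1-t_k^2)=2\coth a-Q/2,\qquad\sum\Delta_k^3=3Q\coth a-4.
\]
Also $\sum_{\ev}f_j(X_j^0)=2\tanh a$ by \eqref{eq:rec}. The terms in $Q$ cancel, and the size is $M(A+\kappa)=n$. Since $\sum_{\ev}\bar v_j=M\kappa=n-2g$, the genus is $g$.

Keep the labels in $[-j_*,j_*]$, where $j_*=O(\log n)$ is the largest even integer with $MX^0_{j_*}$ above a large constant. Round down the $\bar x_j^\pm$ that join two such labels, the $\bar v_j$ for odd $j$, and the numbers $(\bar l_j-\bar v_j)/2$ for even $j$. The relations then determine the other coordinates. They are nonnegative and within $O(1)$ of their means. Changing $x_1^+$ and $(l_0-v_0)/2$ by $O(\log n)$ makes the size and genus exactly $n$ and $g$.

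Apply \eqref{eq:poisson} to this profile with $M'=M$. Then $\|X-X^0\|_1=O(\log n/n)$. By \eqref{eq:rec}, $\gamma\sum X^0_jX^0_{j+1}=\frac12\sum X^0_jf_j(X^0_j)$, which turns $MI(X^0)$ into $\sum_j(\bar l_j-\bar v_j)=2g$. Hence $MI(X)=2g+O(\log n)$. Also $|\log\Gamma|=O(\log^2n)$.

It remains to see that each label contributes at least $n^{-C}$ to $P_{X,M}$. A Poisson variable with mean $\mu\in[n^{-3},Cn]$ takes any prescribed value in $\Z_{\ge0}$ within $O(1+\sqrt\mu)$ of $\mu$ with probability at least $n^{-C}$. This handles everything except $(l_j,v_j)$ for even $j$. For these, first sample the cycles of length at least $5$. With probability at least $c$, there are none if $Mw_j^5\le1$, and otherwise their number and total length are within $C(Mw_j^5)^{1/2}$ of their means. The required numbers of cycles of lengths $1$ and $3$ are then values of the kind just described.
\end{proof}

\begin{proposition}\label{prop:stab}
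For every regular tree there is $h\in\mathbb R$ with the following property. For all $j$, each coordinate of the profile at label $j$ differs from its mean under $P_{X^h,M}$ by at most
\begin{equation}\label{eq:stab}
C\big((\Lambda nX_j^h)^{1/2}+\Lambda\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\varepsilon=\sqrt{\Lambda/n}$. The first regularity condition gives $M'=M(1+O(\varepsilon))$. By \eqref{eq:maxX}, the $w_j$ are bounded away from $1$. So the second condition and Bernstein's inequality show that each coordinate at label $j$ is within $Cn(\varepsilon\sqrt{X_j}+\varepsilon^2)$ of its mean under $P_{X,M'}$. Comparing \eqref{eq:rel} with \eqref{eq:defect}, we get $|E_j|\le C\varepsilon(X_{j-1}+X_j+X_{j+1})^{1/2}+C\varepsilon^2$. As $f_j(x)\le x$, this implies $X_{j\pm1}\le C(X_j+\varepsilon^2)$. Using also \eqref{eq:euler}, we obtain
\begin{equation}\label{eq:approx}
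|E_j|\le C(\varepsilon\sqrt{X_j}+\varepsilon^2),\qquad\sum_{\ev}\log(1+X_j)=\kappa+o(1).
\end{equation}
It suffices to find $h$ such that $e_j=X_j-X^h_j$ is $O(\omega_j)$, where $\omega_j=\varepsilon e^{-a|j-2h|/2}+\varepsilon^2$.

Fix a small $\eta>0$. On a half-line where $X$ and $X^h$ are $O(\eta)$, subtracting \eqref{eq:rec} for $X^h$ from \eqref{eq:approx} gives
\[
(1-C\eta)|e_j|\le\gamma(|e_{j-1}|+|e_{j+1}|)+C_\eta\omega_j.
\]
Here we used $\varepsilon\sqrt{|e_j|}\le\eta|e_j|+\varepsilon^2/\eta$. On the other hand, $\gamma(\omega_{j-1}+\omega_{j+1})\le\omega_j\cosh(a/2)/\cosh a$. Consider the finite supremum of $|e_j|/\omega_j$ on the half-line. For small $\eta$, we see that $e_j=O(\omega_j)$ on the whole half-line as soon as this holds at its endpoint.

Let $j_0+1$ be the first index at which $X$ exceeds $\eta$. It exists by \eqref{eq:maxX}, and $\gamma\eta/2\le X_{j_0}\le\eta$ by \eqref{eq:approx}. Choose $h\ge j_0/2$ with $X^h_{j_0}=X_{j_0}$. Then $2h-j_0=O(1)$, and the preceding paragraph gives $e_j=O(\omega_j)$ for $j\le j_0$. Iterating the recurrence extends this bound to $j\le j_0+B$, for any fixed $B$.

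Choose $B$ with $\sum_{j\ge j_0+B-2}X_j^h\le\eta^2$. The sum in \eqref{eq:approx} equals $\kappa$ for $X^h$, and $\sum_{j\le j_0+B}|e_j|=o(1)$. Hence $X_j=O(\eta^2)$ for even $j\ge j_0+B-2$, and then also for the neighbouring odd $j$. The half-line argument now applies to $[j_0+B,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
For a regular tree, Proposition~\ref{prop:stab} gives $v_{2k}=s(k-h)+O(\sqrt{\Lambda s(k-h)}+\Lambda)$. Since $s(\cdot-h)/(M\kappa)$ has mean $h$,
\begin{equation}\label{eq:hrho}
h(\rho)=h+k_0+O(\sqrt{\Lambda/n}).
\end{equation}
As $|s'|\le Cs$, the bound \eqref{eq:profile} holds for $u=\rho$. It therefore fails at a uniform vertex of eccentricity at most $H$ with probability at most $e^{-\Lambda/2}$. A union bound and (F1) complete the proof.
\end{proof}

\section{The law of distances (Theorem~\ref{thm:dist})}

\subsection{The extreme labels}
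Let $-2k_-$ and $2k_+$ be the extreme even labels of the tree. Then $k_0=k_-+1$ and $\ecc(\rho)=k_-+k_++1$. Put $J=2\lfloor0.9L\rfloor$. The two \emph{tails} consist of the nodes with label at least $J$, and of those with label at most $-J$. The tree is \emph{centred} if the tails have at most $n^{1/8}$ nodes, and \emph{clean} if the permutation fixes all their leaves. By \eqref{eq:stab}, a regular tree with $|h|\le L/100$ is centred. Conversely, a regular tree with at most $2n^{1/8}$ nodes in its tails has $|h|\le L/30$.

The upper tail is a forest of $p=x^+_{J-1}$ \emph{excursions}, that is, trees with root label $J$ stopped at label $J-1$. The nodes where they are stopped are called \emph{exits}. Let $q=x_J^-$ be the total number of exits and $l$ the total number of leaves, exits excluded. The \emph{data} of the tree are its profile on $(-J,J)$ and the numbers $q,l$ of each tail.

Let $\mathcal G$ be the event that the tree is clean and has the same data as some regular clean tree with $|h|\le L/30$. On $\mathcal G$ we fix such an $h$ as a function of the data.

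\begin{lemma}\label{lem:tails}
Condition on $\mathcal G$ and on the data. Up to a density $1+O(n^{-c})$, the profiles of the two tails are independent. For $0.95L\le k\le20L$ and $\mu=e^{-\kappa(k+1\mp h-L)}$,
\begin{equation}\label{eq:gumbel}
\PP(k_\pm\ge k)=\mu\big(1+O(n^{-c}+\mu)\big),\qquad\PP(k_\pm<k)=e^{-\mu}+o(1).
\end{equation}
For $-J/2<k\le20L$, we have $\E[v_{2k}]=s(k-h)(1+O(n^{-c}))$.
\end{lemma}

\begin{proof}
For a clean tree, the factors of \eqref{eq:W} with $j\ge J$ multiply to the number \eqref{eq:forest} of forests of $p$ excursions. The same holds for the lower tail. This is the Markov property of \cite{MD,DMD}. Given the data, $\nu$ varies by a factor $1+O(n^{-c})$. Up to this factor, the tail profiles are those of independent uniform forests with prescribed $(p,q,l)$.

By symmetry we treat only the upper tail. A forest with given $(p,q,l)$ has $2(l-p)+q$ internal nodes. So the uniform forest consists of $p$ independent excursions with law $\Pi_J$, conditioned on the sum of the vectors $\chi=(\text{exits},\text{leaves})$. This vector takes the values $(0,1)$, $(1,1)$ and $(0,2)$, and $p\asymp nX_J^h\ge n^{1/16}$.

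To apply Lemma~\ref{lem:cond}, we must compare $(q,l)$ with $p\E\chi$. Let $m_j$ be the mean of $\chi$ when the root has label $j\ge J$, and let $m_{J-1}=(1,0)$. These vectors are bounded. To a node labelled $j$ assign
\[
(0,1)\1_{\text{leaf}}+\sum_{\text{children}}m_{\text{label}}-m_j.
\]
These vectors sum over the tail to $(q,l)-p\E\chi$, and each has mean zero under $\Pi_j$. In a regular tree with our data, the number of nodes of each kind with label $j\ge J$ differs from $n_j$ times its $\Pi_j$-probability by at most a constant times \eqref{eq:stab}. Hence $|(q,l)-p\E\chi|\le C(\sqrt{\Lambda p}+\Lambda H)\le p^{2/3}$, as required.

Let $\bar q$ be the mean number of exits of one excursion. Up to factors $1+O(n^{-c})$, we have $p=M\gamma X^h_{J-1}$ and $p\bar q\,\vartheta_{J-1}=M\gamma X^h_J$. With $u_j=\vartheta_je^{aj}$, this gives
\begin{equation}\label{eq:wronsk}
p(u_J-\bar q\,u_{J-1})=4M\sigma\tanh a\;e^{\kappa h}\,(1+O(n^{-c})).
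\end{equation}
A tree with law $\Pi_J$ is an excursion with independent trees of law $\Pi_{J-1}$ attached to its exits. By \eqref{eq:green}, for $j\le2k$ the mean number of leaves labelled $2k$ under $\Pi_j$ is $u_je^{-\kappa k}\coth a$. So \eqref{eq:wronsk} and Lemma~\ref{lem:cond} give the claim on $\E[v_{2k}]$ for $2k\ge J$. For $|2k|<J$ it is part of the data.

By \eqref{eq:hit}, for $k\ge0.95L$ and $j\in\{J-1,J\}$, the label $2k$ is reached under $\Pi_j$ with probability $4\sigma u_je^{-\kappa(k+1)}(1+O(n^{-c}))$. The event that two of the pieces (the excursion and the attached trees) reach it is smaller by a factor $O(n^{-c})$, by Cauchy--Schwarz. So the expected number of excursions reaching $2k$ is
\[
16M\sigma^2\tanh a\;e^{-\kappa(k+1-h)}(1+O(n^{-c}))=\mu(1+O(n^{-c})).
\]
By Lemma~\ref{lem:cond}, the $m$-th factorial moment of this number is $\mu^m(1+O(n^{-c}))$ for each fixed $m$. This proves \eqref{eq:gumbel}.
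\end{proof}

Let $\mathcal B$ be the event that $\ecc(\rho)\le H$ and that the tree is regular and centred, but not clean.

\begin{lemma}\label{lem:except}
For every function $\Phi=\Phi(T,\rho)$ with values in $[0,1]$,
\begin{equation}\label{eq:reduce}
\E[\Phi;\mathcal G]-O(n^{-10})\le\E[\Phi;\ecc(\rho)\le H]\le(1+O(n^{-c}))\,\E[\Phi;\mathcal G\cup\mathcal B]+O(n^{-10}).
\end{equation}
Moreover, for $k\ge0$,
\begin{equation}\label{eq:bad}
\PP\big(\mathcal B,\ \max(k_-,k_+)\ge k\big)\le Cn^{-13/8}\min\big(1,n^{1/30}e^{-\kappa(k-L)}\big)+O(n^{-10}).
\end{equation}
In particular, $\PP(\mathcal G)\to1$ and $\PP(10L<\ecc(\rho)\le H)=O(n^{-3})$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:gumbel}. For the second, consider the property that $|k_0-h(\rho)|\le L/200$ for all but a fraction $n^{-c}$ of the edges among which the choice of Proposition~\ref{prop:product}.3 is made. It depends only on $(T,\rho)$, and for small $c$ it holds whenever the tree is regular. If the chosen edge satisfies this inequality and the tree is regular, then the tree is centred, by \eqref{eq:hrho}. Proposition~\ref{prop:count}.3 now gives \eqref{eq:reduce}.

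For \eqref{eq:bad}, take a nontrivial cycle in a tail. If its label is even, turn two consecutive elements into fixed points. If its label is odd, delete the cycle and give each of its three leaves one child, which is a fixed leaf in the same tail. The result lies in $\mathcal T(n,g-1)$ or $\mathcal T(n+1,g-1)$, and $k_\pm$ do not decrease. The operation is at most $Cn^{3/8}$-to-one. By (F3), the target sets have at most $Cn^{-2}\,\mathrm{Card}\,\mathcal T(n,g)$ elements.

Repeat until the tree is clean, but at most seven times. Each step gains a factor $Cn^{-13/8}$, so trees that need seven steps contribute $O(n^{-10})$. In the other cases the image is short and clean, with at most $2n^{1/8}$ nodes in its tails. Proposition~\ref{prop:count}.3 and \eqref{eq:gumbel}, applied to its size and genus, give \eqref{eq:bad}.
\end{proof}

By \eqref{eq:hrho} and \eqref{eq:gumbel}, the variable $h(\rho)-L$ is tight. More precisely, given the data, the following description holds asymptotically:
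\begin{equation}\label{eq:descr}
\begin{gathered}
h(\rho)\text{ is the first point of }h+\Z\text{ above }L-1+G_1/\kappa,\\
\ecc(\rho)=\lceil h(\rho)+L-2+G_2/\kappa\rceil.
\end{gathered}
\end{equation}
Theorem~\ref{thm:profile} then shows that $d(u_1,u_2)-L$ is tight. The law of $h$ modulo $1$ is still unknown. It will come from the symmetry of the distance.

\subsection{Several sources}
\begin{lemma}\label{lem:multi}
Fix integers $k_1,\dots,k_m$, and let $u_1,\dots,u_m,v$ be independent uniform vertices. Then, in probability,
\[
\PP\big(d(u_i,v)>\lfloor L\rfloor+k_i\text{ for all }i\ \big|\ T,u_1,\dots,u_m\big)-\psi\Big(\sum_{i}e^{\kappa(\lfloor L\rfloor+k_i-h(u_i))}\Big)\longrightarrow0.
\]
\end{lemma}

\begin{proof}
For $m=1$ this follows from Theorem~\ref{thm:profile} and \eqref{eq:psi}. Let $m\ge2$, and choose fixed integers $r_i\ge1$ such that $r_i+k_i$ does not depend on $i$. Slit an edge at each $u_i$ and insert one triangle, leaving a hole bounded by a loop at $u_i$. Glue to it a chain of $r_i$ annuli, each made of two triangles between two loops. Glue the $m$ free loops to the sides of a triangulated $m$-gon without inner vertices, or to each other if $m=2$. The ends of the chains become a single vertex $\rho'$ of a triangulation $T'$, and
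\[
d_{T'}(\rho',v)=\min_i\big(r_i+d(u_i,v)\big)\qquad\text{for every vertex $v$ of }T.
\]
The size and genus of $T'$ are $n'=n+O(1)$ and $g'=g+m-1$, and the construction is at most $n^C$-to-one. By Proposition~\ref{prop:count} and (F1), $\tau(n',g')\le e^{C\log^3n}\tau(n,g)$. This loss is absorbed by the bound $e^{-\Lambda/2}$ in the proof of Theorem~\ref{thm:profile}. So, with probability tending to one, $(T',\rho')$ satisfies \eqref{eq:profile}, with some mean distance $h'\ge0$.

With probability tending to one, the balls of radius $L/3$ around the $u_i$ are disjoint. At distance $\lfloor L/3\rfloor$ from $\rho'$, the sphere sizes of the sources therefore add up, and they are of order $n^{1/3}$. By \eqref{eq:profile} for $T$ and $T'$,
\[
e^{-\kappa h'}=(1+o(1))\sum_ie^{-\kappa(r_i+h(u_i))}.
\]
We conclude with \eqref{eq:psi}.
\end{proof}

It is enough to prove Theorems~\ref{thm:dist} and \ref{thm:diam} along subsequences on which $L$ converges modulo $1$. Let $\mathbb L$ be the limit of the lattices $\Z-L$, and let $\lceil\cdot\rceil_{\mathbb L}$ denote rounding up to $\mathbb L$. In limit objects we write $\kappa$ for $\kappa_\theta$. The marks in the next statement will be used for the diameter.

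\begin{proposition}\label{prop:array}
Give each vertex $u$ a real mark $\mathsf m(u)$ depending on $T$, with $\mathsf m(u_1)$ tight. Let $(\eta_i,\mathsf m_i,D_{ij})$ be a subsequential limit in law of $(h(u_i)-L,\mathsf m(u_i),d(u_i,u_j)-L)_{i\ne j}$. The pairs $(\eta_i,\mathsf m_i)$ are i.i.d.\ conditionally on some random variable, and the conditional law of $\eta_i$ is that of $G_1/\kappa-U_1$. Moreover,
\[
D_{ij}=\lceil\eta_i+\eta_j-G_{ij}/\kappa\rceil_{\mathbb L}\qquad(i<j),
\]
where the $G_{ij}$ are independent of all these variables.
\end{proposition}

\begin{proof}
By the Aldous--Hoover theorem \cite[Theorem 7.22]{Kal}, there are independent uniform variables $\zeta_0,\zeta_i,\zeta_{\{i,j\}}$ such that $(\eta_i,\mathsf m_i)$ is a function of $(\zeta_0,\zeta_i)$ and $D_{ij}$ is a symmetric function of $(\zeta_0,\zeta_i,\zeta_j,\zeta_{\{i,j\}})$. Condition on $\zeta_0$, write $\eta_i=\eta(\zeta_i)$, and for $k\in\mathbb L$ let
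\[
K_k(z,z')=\PP(D_{12}>k\mid\zeta_0,\ \zeta_1=z,\ \zeta_2=z').
\]
Lemma~\ref{lem:multi} passes to the limit, because the second moment of the difference it involves can be written with two copies of $v$. Now $\psi(w)=\E[e^{-wY}]$ for $Y=e^{\kappa U_1-G_1}$. So, for all $m$, all $k_i\in\mathbb L$ and almost all $z_1,\dots,z_m$,
\[
\int_0^1\prod_iK_{k_i}(z_i,z)\,dz=\E\Big[\prod_i\exp\big(-Ye^{\kappa(k_i-\eta(z_i))}\big)\Big].
\]
Consider the random elements $(K_k(\cdot,\zeta_1))_k$ and $(\exp(-Ye^{\kappa(k-\eta(\cdot))}))_k$ of $L^2([0,1])^{\mathbb L}$. They are bounded, and their integrals against test functions have the same joint moments. Hence they have the same law. Thus there is a function $Y(z)$, with $Y(\zeta_1)$ distributed as $Y$, such that almost everywhere
\[
K_k(z',z)=\exp\big(-Y(z)e^{\kappa(k-\eta(z'))}\big).
\]
Since $K_k$ is symmetric, $Y(z)e^{\kappa\eta(z)}$ is a constant $e^{\kappa b}$, with $b=b(\zeta_0)$. So $\eta_1$ has the law of $b+G_1/\kappa-U_1$, with $b$ independent of $(G_1,U_1)$.

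In particular $\eta_1$ is uniform modulo $1$. By \eqref{eq:hrho}, $h$ is asymptotically uniform modulo $1$. Then \eqref{eq:descr} shows that $\eta_1$ also has the law of $G_1/\kappa-U_1$. The characteristic function of $b$ therefore equals $1$ near the origin, and $b=0$. Finally $K_k(\zeta_i,\zeta_j)=\exp(-e^{\kappa(k-\eta_i-\eta_j)})$, which is the claimed law of $D_{ij}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Point 1 follows from Proposition~\ref{prop:array}, and point 2 then follows from \eqref{eq:descr}. Indeed, for integer-valued vectors, convergence in law after an integer shift is convergence in total variation.
\end{proof}

\section{The law of the diameter (Theorem~\ref{thm:diam})}

We decompose $T$ into a core and planar pieces, and show that the diameter is attained at the tips of two of the highest pieces. The difficulty is to exclude lower pieces attached at unusually distant points of the core: a direct first moment bound loses a factor $\log n$. We remove this factor using the exact form of the tail of the two-point function.

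\subsection{The tail of the two-point function}
Let $v$ be a uniform vertex independent of $\rho$, and set
\[
F(i)=e^{\kappa i}\,\PP\big(d(\rho,v)=\lfloor L\rfloor+i,\ \ecc(\rho)\le H\big).
\]

\begin{lemma}\label{lem:affine}
There are bounded numbers $\alpha_n,\beta_n$ such that $F(i)=\alpha_ni+\beta_n+O(e^{-ci}+n^{-c})$ for $0\le i\le2.5L$.
\end{lemma}

\begin{proof}
Let $D=\lfloor L\rfloor+i$, and apply \eqref{eq:reduce} to $\Phi=N_D(\rho)/V=v_{2(D-1-k_-)}/V$. On $\mathcal B$ we have $\Phi\le C(n^{1/30}e^{-\kappa(D-k_-)}+\Lambda/n)$. Using this bound for $k_-\le5L$ and $\Phi\le1$ otherwise, \eqref{eq:bad} gives $e^{\kappa i}\E[\Phi;\mathcal B]=O(n^{-c})$.

Now condition on $\mathcal G$ and the data. By \eqref{eq:gumbel}, the event $D-1-k_-\le-J/2$ has probability $O(n^{-c}e^{-\kappa i})$. Hence, by Lemma~\ref{lem:tails},
\[
e^{\kappa(D-1-L)}\E[\Phi]=(1+O(n^{-c}))\sum_{0\le k\le5L}P(k)\,Q(D-1-k)+O(n^{-c}),
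\]
where, for some bounded constants $c_1,c_2$,
\begin{align*}
P(k)&=e^{\kappa(k+h-L)}\,\PP(k_-=k)=c_1\1_{k\ge L-h}+O(e^{-\kappa|k+h-L|}+n^{-c}),\\
Q(k)&=e^{\kappa(k-h)}s(k-h)/V=c_2\1_{k\ge h}+O(e^{-\kappa|k-h|}).
\end{align*}
The convolution of two sequences that are exponentially close to step functions is affine up to an exponentially small error. So the sum equals $c_1c_2i+\beta+O(e^{-ci}+n^{-c})$, with $\beta$ bounded and independent of $i$. It remains to average over the data.
\end{proof}

\subsection{The core and its pockets}
A \emph{pocket} of size $j\ge1$ is a triangulation of the disc with $2j-1$ faces whose boundary is a loop. Its boundary vertex is its \emph{base}, and it has $j$ other vertices. To insert it at an oriented edge, slit the edge and fill the hole with one triangle and the pocket, placing the base at the origin of the edge. This increases the size by $j$ and preserves existing distances. Every path leaving the pocket passes through its base. A \emph{bundle} is a finite sequence of pockets, each assigned to one of the two ends of an edge.

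In the dual map, pockets are the planar sides of bridges. As $g\ge1$ and genus is additive across a bridge, two pockets of $T$ are nested or disjoint. Removing the maximal ones leaves a triangulation $K$ without pockets, the \emph{core}. We root it at a uniform oriented edge. If $K$ has size $m$, then $T$ is obtained by inserting a bundle in each of its $3m$ edges. Given $K$, the bundles are uniform subject to having total size $n-m$.

A \emph{free} pocket or bundle is sampled with weight $\lambda^{\text{size}}$. Two pockets glued along their boundaries form a planar triangulation pointed at the base. Its mobile, cut at the edge crossing the loop, is a pair of coding trees with root label $1$, positive labels and no odd leaves. So the generating functions of pockets and of such trees have the same square, with vertices at distance $r$ corresponding to leaves labelled $2r$. Let $\mathcal P$ be the event that all labels are positive. The sphere sizes of a free pocket are then distributed as $(l_{2r})_{r\ge1}$ under $\Pi_1(\cdot\mid\mathcal P)$, and the total weight of pockets is $tS\,\Pi_1(\mathcal P)<1/2$. A free bundle thus consists of a geometric number of free pockets, and its size has an exponential tail.

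For an oriented edge $e$ and $r\ge1$, let $Z_r(e)$ count the vertices at distance $r$ from the origin of $e$ in the pockets assigned to that end. Let $\hgt(e)$ be the largest $r$ with $Z_r(e)>0$, or $0$ if there is none. Distances $d(e,f)$ and mean distances $h(e)$ refer to the origins of the edges.

\begin{lemma}\label{lem:pocket}
For a free bundle, there is $z_\infty\asymp1$ such that
\[
z_r:=\E[Z_r(e)]=z_\infty e^{-\kappa r}(1+O(e^{-cr})),\qquad\PP(\hgt(e)\ge r)=4\sigma\tanh a\;e^{-\kappa}\,z_r\,(1+O(e^{-cr})).
\]
\end{lemma}

\begin{proof}
It suffices to treat one pocket. Under $\Pi_1$, stop the tree at label $2i$, where $1\le i\le r$. Let $N$ be the number of stopped nodes, let $\mathcal P_i$ be the event that the stopped tree has positive labels, and put $y_i=\Pi_1[N;\mathcal P_i]$. By \eqref{eq:green}, $\Pi_1[N^2]\le Ce^{-\kappa i}$. On $\mathcal P_i\setminus\mathcal P$, some descendant of a stopped node has label $0$. So \eqref{eq:green} also gives $\Pi_1[l_{2r};\mathcal P_i\setminus\mathcal P]\le Ce^{-\kappa(r+i)}$. Consequently
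\begin{align*}
\Pi_1[l_{2r};\mathcal P]&=y_i\coth a\;e^{-\kappa(r-i)}+O(e^{-\kappa(r+i)}),\\
\Pi_1(l_{2r}>0,\mathcal P)&=4\sigma y_i\,e^{-\kappa(r-i+1)}+O(e^{-\kappa(r+i)}+e^{-\kappa(2r-i)}),
\end{align*}
where the second line uses \eqref{eq:hit}. The first line holds for all $r\ge i$, so $e^{\kappa r}\Pi_1[l_{2r};\mathcal P]$ converges exponentially fast. The limit is positive. Indeed, for a large fixed $i$, \eqref{eq:green} gives $\Pi_{2i}[l_{2r};\mathcal P]\ge e^{-\kappa(r-i)}(1-Ce^{-\kappa i})$, and $\Pi_1(N=1,\mathcal P_i)>0$. Taking $i=\lfloor r/2\rfloor$ in both lines completes the proof.
\end{proof}

Let $\Sigma_m$ be the total size of $3m$ independent free bundles. Let $\mathcal K$ be the event that $\diam K\le20L$ and that the size $m$ of $K$ satisfies $|n-m-\E\Sigma_m|\le n^{3/5}$. Given a core in $\mathcal K$, Lemma~\ref{lem:cond} applies to the bundles.

\begin{lemma}\label{lem:core}
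The symmetric difference of $\mathcal K$ and $\{\ecc(\rho)\le H\}$ has probability $O(n^{-3})$.
\end{lemma}

\begin{proof}
Count unrooted triangulations with weight $\lambda^{\text{size}}/|\mathrm{Aut}|$. Let $w_m$ be the total weight of those of genus $g$, and of any size, whose core has size $m$ and diameter at most $20L$. Then
\[
\PP(K\text{ has size }m,\ \diam K\le20L)=\frac{6n\,w_m}{\lambda^n\tau(n,g)}\,\PP(\Sigma_m=n-m).
\]
Under the weight defining $w_m$, the bundles are free and independent. For $2g-1\le m\le n$, at least half of this weight is therefore carried by triangulations with size at most $Cn$, diameter at most $H$ and at least two vertices. Points 1 and 2 of Proposition~\ref{prop:count} bound the fraction above by $e^{C\log^3n}$. By Bernstein's inequality, the values of $m$ excluded from $\mathcal K$ contribute a negligible probability.

If $\ecc(\rho)\le H$, then $\diam K\le20L$ outside an event of probability $O(n^{-3})$, by Lemma~\ref{lem:except}. Conversely, on $\mathcal K$ all bundles have size at most $C\log n$ outside an event of probability $O(n^{-3})$, and then $\ecc(\rho)\le H$.
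\end{proof}

For $j\in\Z$, let
\[
\mu_j=e^{\kappa j}V^{-2}\,\E\big[\mathrm{Card}\{(e,f):d(e,f)=\lfloor L\rfloor+j\};\mathcal K\big],
\]
where $e$ and $f$ range over the oriented edges of $K$.

\begin{lemma}\label{lem:ui}
With probability tending to one, $\diam K\le\lfloor L\rfloor+2.1L$. Moreover, for fixed $B\ge1$,
\[
\sum_{B\le j\le2.1L}j\mu_j\le C/B+o(1),
\]
where $C$ does not depend on $B$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:core}, replacing $\{\ecc(\rho)\le H\}$ by $\mathcal K$ changes $F(i)$ by $O(n^{-c})$ for $i\le2.5L$. We compute the resulting quantity given $K$, using Lemma~\ref{lem:cond}. Put $D=\lfloor L\rfloor+i$. Two vertices at distance $D$ in the same bundle force a height of at least $(D-1)/2$. Such pairs contribute at most $CH^2n^{-1}e^{\kappa(i-D/2)}=O(n^{-c})$.

For the other pairs, the distance is the sum of two distances to a base and a distance in $K$. For a vertex $w$ of $K$, let $z^w_0=1$ and $z^w_r=\deg_K(w)z_r$ for $r\ge1$. By Lemma~\ref{lem:pocket},
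\[
0\le\frac{e^{\kappa r}(z^w*z^{w'})_r}{\deg_K(w)\deg_K(w')}=z_\infty^2r+\beta_{w,w'}+O(e^{-cr}),
\]
with $\beta_{w,w'}$ uniformly bounded. Hence there are bounded numbers $\beta'_j$ such that
\begin{equation}\label{eq:conv}
F(i)=\sum_{j\le i}\mu_j\big(z_\infty^2(i-j)+\beta_j'+O(e^{-c(i-j)})\big)+O(n^{-c}),
\end{equation}
and each summand is nonnegative. Taking $i=\lfloor2.5L\rfloor$ gives $\sum_{j\le2.4L}\mu_j\le C$. So the expected number of pairs in $K$ at distance $\lfloor L\rfloor+\lceil2.1L\rceil$ tends to zero, which proves the first claim.

Let $\delta=\lfloor i/50\rfloor$. By Lemma~\ref{lem:affine}, $F(i+\delta)-2F(i)+F(i-\delta)=O(e^{-ci}+n^{-c})$. Taking the same second difference in \eqref{eq:conv}, we get
\[
\sum_j\mu_j\,(\delta-|j-i|)_+\le C\sum_{|j-i|\le2\delta}\mu_j+C(e^{-ci}+n^{-c}).
\]
Sum over a geometric sequence of values of $i$, with ratio close enough to $1$ that the intervals $|j-i|\le\delta/2$ cover $[B,yL]$. The larger intervals have bounded overlap. For large $B$ and $y\le2.25$, this yields
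\[
\sum_{B\le j\le yL}j\mu_j\le C\sum_{B/2\le j\le1.06\,yL}\mu_j+Ce^{-cB}+o(1).
\]
The choice $y=2.25$ gives $\sum_{0\le j\le2.25L}j\mu_j\le C$. For $y=2.1$, the sum on the right is then at most $C/B$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diam}}
We work on $\mathcal K$, whose probability tends to one. On this event the number of oriented edges of $K$ is $(\bar d+o(1))V$ for a constant $\bar d>0$.

\medskip\noindent\emph{Step 1: only the highest pockets matter.}
Let $\Delta_B$ be the maximum of $\hgt(e)+\hgt(f)+d(e,f)$ over oriented edges $e,f$ with distinct underlying edges and heights larger than $L-B$. Without the restriction on heights, this maximum equals $\diam T$ as soon as it exceeds $2\max_e\hgt(e)+1$.

Fix $b>0$. By Lemmas~\ref{lem:cond} and \ref{lem:pocket}, all heights are at most $L+b$ outside an event of probability $Ce^{-\kappa b}+o(1)$. Suppose that $d(e,f)=\lfloor L\rfloor+j$, and consider the event
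\[
\hgt(e)\le L-B,\qquad\hgt(f)\le L+b,\qquad\hgt(e)+\hgt(f)+d(e,f)\ge3L-b.
\]
It requires $j\ge B-2b$ and leaves at most $j+2b+1$ possible values for $\hgt(e)$. For $B>2b+1$, its probability given $K$ is thus at most $C_b\,j\,e^{\kappa j}n^{-2}$. Lemma~\ref{lem:ui} gives
\begin{equation}\label{eq:step1}
\PP(\diam T\ne\Delta_B)\le Ce^{-\kappa b}+\PP(\Delta_B<3L-b)+\frac{C_b}{B-2b}+o(1).
\end{equation}

\medskip\noindent\emph{Step 2: the limit of the highest pockets.}
Pass to a subsequence on which $z_\infty$ converges. Given $K$, Lemmas~\ref{lem:cond} and \ref{lem:pocket} give the factorial moments of the point process of the numbers $\hgt(e)-L$. The two ends of one edge are both higher than $L-B$ with probability $O(n^{-2})$, so such edges can be ignored. The limit is a Poisson process $(y_i)$ on $\mathbb L$, whatever the core in $\mathcal K$. Using $V\sim M\kappa$, the definition of $L$ and $4\sigma=e^\kappa(1-e^{-\kappa})^2$, its intensity at $y$ is
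\begin{equation}\label{eq:int}
\frac{\bar d\,z_\infty}{1-e^{-\kappa}}\,\kappa e^{-\kappa(y+2)}.
\end{equation}
By exchangeability of the bundles, the edges carrying these heights are uniform in $K$ and independent of the heights.

Apply Proposition~\ref{prop:array} with $\mathsf m(u)$ proportional to $\deg_K(u)$, equal to zero outside $K$, and of average $1$. These marks are uniformly integrable by (F2). Weighting by their product turns uniform vertices into origins of uniform oriented edges of $K$. So, along a subsequence, the distances between the highest edges, minus $L$, converge to
\[
\lceil\eta_i+\eta_j-G_{ij}/\kappa\rceil_{\mathbb L}.
\]
Here the $\eta_i$ are i.i.d.\ given a possibly random law $\varpi$, which is the limit of the empirical law of $h(e)-L$. This array is independent of $(y_i)$.

\medskip\noindent\emph{Step 3: identification of the intensity.}
Fix $r\ge1$ and a bounded Lipschitz function $\phi$. We claim that the average over $e$ of $\phi(h(e)-L)(Z_r(e)-z_r)$ tends to zero in $L^2$. Write its second moment using two uniform edges, and exchange their bundles with those of two further uniform edges. This preserves the law of $T$, and changes $h$ by $o(1)$ on $K$. The second moment is therefore at most $o(1)$ plus a constant times that of the average of $Z_r(e)-z_r$. The latter tends to zero by Lemma~\ref{lem:cond}, which proves the claim.

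A vertex counted by $Z_r(e)$ has mean distance $h(e)+r+o(1)$. By Proposition~\ref{prop:array}, the empirical law of $h(u)-L$ over all vertices converges to that of $G_1/\kappa-U_1$. Splitting the vertices according to $r$, we get, almost surely,
\[
\Big(e^{-e^{-\kappa(x+1)}}-e^{-e^{-\kappa x}}\Big)dx=\varpi_0(dx)+\bar d\sum_{r\ge1}z_r\,\varpi(dx-r),
\]
where $\varpi_0\le\bar d\varpi$ comes from the vertices of $K$. The density on the left is equivalent to $(1-e^{-\kappa})e^{-\kappa x}$ at $+\infty$. Since $z_r\ge ce^{-\kappa r}$, it follows that $\int e^{\kappa x}\varpi(dx)<\infty$. Multiply the identity by $e^{\kappa x}$ and translate it by integers tending to infinity. Dominated convergence gives
\[
\bar d\,z_\infty\sum_{r\in\Z}e^{-\kappa r}\varpi(dx-r)=(1-e^{-\kappa})\,e^{-\kappa x}dx.
\]
By translation, the same holds with $\mathbb L$ in place of $\Z$. In view of \eqref{eq:int}, given $\varpi$, the points $y_i+\eta_i$ form a Poisson process with intensity $\kappa e^{-\kappa(x+2)}dx$. They can thus be written as $\xi_i/\kappa-2$.

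\medskip

Heights are integers, so they can be moved inside the rounding. Therefore $\Delta_B\approx\lceil3L-4+\Xi_B/\kappa\rceil$, where $\Xi_B$ is the maximum of $\xi_i+\xi_j-G_{ij}$ over pairs with $y_i,y_j>-B$, and $B$ is chosen with $-B\notin\mathbb L$. Almost surely $\Xi_B=\Xi$ for large $B$. Letting $n$, then $B$, then $b$ tend to infinity in \eqref{eq:step1} completes the proof. \qed

\end{document}
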